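# Convergence of a finite element–finite volume scheme to weak solutions of compressible one- and two-phase flow for all γ > 9/8

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the scheme of Feireisl, Petcu and She for the compressible Navier–Stokes–Allen–Cahn system converges strongly, along subsequences, to a finite-energy weak solution. The result holds for arbitrary finite-energy data, for every adiabatic exponent γ > 9/8 in three dimensions and every γ > 1 in two. No artificial pressure is added, and no bound on the numerical solutions is assumed. The scheme contains Karper's method for the Navier–Stokes equations, for which convergence to weak solutions was known only for γ > 3.

## 1. Introduction

Let $\Omega=\mathbb T^d$ with $d\in\{2,3\}$, let $Q=(0,T)\times\Omega$, and let $\nu>0$, $\eta\ge0$. The model of [FPS], with pressure $p=\rho^\gamma$, is

$$
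\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\nu\Delta u+\eta\nabla\operatorname{div}u-\mu\nabla c,\\
&\partial_tc+u\cdot\nabla c=\mu=\Delta c-F'(c).
\end{aligned}\tag{1.1}
$$

Here $F(c)=\frac14(c^2-1)^2$ for $|c|\le1$ and $F(c)=(|c|-1)^2$ otherwise. The case $c\equiv1$ is the isentropic Navier–Stokes system. With $P=\rho^\gamma/(\gamma-1)$, the energy is

$$\mathcal E=\int_\Omega\tfrac12\rho|u|^2+P(\rho)+\tfrac12|\nabla c|^2+F(c).$$

A *weak solution* is a triple with

$$0\le\rho\in L^\infty L^\gamma,\quad \rho|u|^2\in L^\infty L^1,\quad u\in L^2H^1,\quad c\in L^\infty H^1\cap L^2H^2$$

that satisfies (1.1) and the initial conditions in distributions. We also require the renormalized continuity equation and, for a.e. $t$,

$$\mathcal E(t)+\int_0^t\!\!\int_\Omega\nu|\nabla u|^2+\eta|\operatorname{div}u|^2+\mu^2\le\mathcal E_0 .$$

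No defect measures are allowed.

### 1.1 Previous results

**Numerical methods.** Karper [K] proved convergence of a finite element–finite volume scheme to weak solutions of the Navier–Stokes system for $\gamma>3$; see also [FKP]. This range excludes gases, for which $\gamma\le5/3$. For smaller exponents, the results I know of are of three kinds.

- Convergence to dissipative or measure-valued solutions, which may contain defects [FL, FLMS, FPS]. The defects are known to vanish as long as a strong solution exists.
- Convergence to weak solutions of the stationary problem for $\gamma>3/2$ [PS].
- Convergence to weak solutions of the Navier–Stokes–Fourier system, assuming that the numerical solutions are uniformly bounded and stay away from vacuum [FLSY].

**Existence theory.** In three dimensions, weak solutions of the Navier–Stokes system exist for $\gamma\ge9/5$ by Lions [L] and for $\gamma>3/2$ by Feireisl, Novotný and Petzeltová [FNP]. Two preprints of November 2026 go further. Hong, Peng and Zhu [HPZ] reach $\gamma>4/3$ on the torus, and Liu and Zhang [LZ] reach $\gamma>9/8$ on $\mathbb R^3$. The last three constructions add an artificial pressure and take several successive limits.

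### 1.2 The scheme

Take shape-regular, quasi-uniform simplicial meshes of size $h$ and a time step $\tau\approx h$ dividing $T$. Let $X_h$ be the space of discontinuous piecewise affine functions. Let $V_h\subset X_h^d$ be the Crouzeix–Raviart space, whose elements have continuous face means. A hat denotes the cell average, and $\nabla_h$ is the cellwise gradient.

Discrete functions are constant on each time step. We write $g^-$ for the value at the previous step and $D_tg=(g-g^-)/\tau$.

Number the faces $\sigma$ of each cell $K$. On $K$, let $n_\sigma$ be the outer normal, $u_\sigma$ the face mean of $u$, and $\alpha_\sigma=\max(-u_\sigma\cdot n_\sigma,0)$. For piecewise constant $g$, let $g^\sigma$ be its value in the neighbouring cell. The diffusive upwind operator is

$$\mathcal Ag=\sum_\sigma\frac{|\sigma|}{|K|}\Big[g\,u_\sigma\cdot n_\sigma+(\alpha_\sigma+h^\varepsilon)(g-g^\sigma)\Big].\tag{1.2}$$

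For a fixed $\beta>0$, the interior penalty form is

$$B(a,b)=\int\nabla_ha\cdot\nabla_hb+\sum_{\rm faces}\int_\sigma[\![a]\!]\,n\cdot\{\nabla_hb\}+[\![b]\!]\,n\cdot\{\nabla_ha\}+h^{-1-\beta}[\![a]\!][\![b]\!],$$

where $[\![\cdot]\!]$ is the jump in the direction $n$ and $\{\cdot\}$ is the average.

The unknowns are a piecewise constant $\rho>0$, a velocity $u\in V_h$, and $c,\mu\in X_h$. Put

$$m=\rho\hat u,\qquad S=\nu\nabla_hu+\eta(\operatorname{div}_hu)I,\qquad F_h'=F'(c)+\vartheta\,(c-c^-).$$

The scheme is

$$D_t\rho+\mathcal A\rho=0,\tag{1.3}$$

$$\int(D_tm+\mathcal Am)\cdot\phi+(S-pI):\nabla_h\phi=-\int\mu\nabla_hc\cdot\phi\qquad(\phi\in V_h),\tag{1.4}$$

$$D_tc+u\cdot\nabla_hc=\mu,\qquad \int\mu\psi=-B(c,\psi)-\int F_h'\psi\qquad(\psi\in X_h).\tag{1.5}$$

The choice $\vartheta=\mathbf 1_{|c|\le1}$ gives the scheme of [FPS]. We also allow $\vartheta\equiv1$.

Let $(\rho_0,m_0,c_0)$ have positive mass and finite energy $\mathcal E_0$. Define

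$$\mathcal E_h=\int\big(\tfrac12\rho|\hat u|^2+P(\rho)+F(c)\big)+\tfrac12B(c,c),$$

with $\hat u=m_h^0/\rho_h^0$ at the initial time. We assume

$$0<\rho_h^0\to\rho_0\text{ in }L^\gamma,\quad m_h^0\to m_0\text{ in }L^1,\quad c_h^0\to c_0\text{ in }L^2,\quad \mathcal E_h^0\to\mathcal E_0.$$

For example, take $\rho_h^0=\hat\rho_0+h$, $m_h^0=\hat m_0$, and continuous $c_h^0\in X_h$ converging in $H^1$.

### 1.3 Results

The numerical diffusion exponent will satisfy

$$-1<\varepsilon<1\ \text{ if }\gamma>\frac d2,\qquad -1<\varepsilon<\frac{3\gamma-4}{2-\gamma}\ \text{ if }d=3,\ 1<\gamma\le\frac32.\tag{1.6}$$

**Theorem 1.** *Let $d=2$ and $\gamma>1$, or $d=3$ and $\gamma>9/8$. Assume (1.6). Every sequence of solutions of (1.3)–(1.5) with $h\to0$ has a subsequence such that $u_h\rightharpoonup u$ in $L^2(Q)$ and*

$$\rho_h\to\rho\ \text{ in }L^\gamma(Q),\qquad(\sqrt{\rho_h}\,\hat u_h,\ c_h,\ \nabla_hc_h)\to(\sqrt\rho\,u,\ c,\ \nabla c)\ \text{ in }L^2(Q),\tag{1.7}$$

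*where $(\rho,u,c)$ is a weak solution of (1.1).*

*For $d=3$ and $1<\gamma\le9/8$, the same holds under (1.6) if $\rho_h|\hat u_h|^2$ is equi-integrable.*

**Theorem 2.** *Let $\Omega$ be a bounded Lipschitz polyhedral domain and $c\equiv1$. On boundary faces, require zero face means in $V_h$ and set $g^\sigma=g$. Then Theorem 1 holds for the Navier–Stokes system with $u\in L^2H_0^1$. In this case $\rho_h\to\rho$ in $L^1(Q)$, and (1.7) holds on $(0,T)\times\Omega'$ for every $\Omega'\Subset\Omega$.*

The threshold for numerical convergence thus drops from $3$ to $9/8$, the lowest threshold known for existence. Positive $\varepsilon$, as used in [FPS], is allowed for all $\gamma>4/3$. For air ($\gamma=7/5$) any $\varepsilon\in(-1,1/3)$ works. Negative exponents are also used in [FLSY].

The theorems also give existence of weak solutions for $9/8<\gamma\le4/3$ on the torus and on polyhedral domains, and for the two-phase system in the whole range $\gamma>9/8$. I do not obtain an unconditional result for $d=3$ and $\gamma\le9/8$.

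### 1.4 Method and credit

For small $\gamma$, the Lions–Feireisl method tests the momentum equation with $\nabla\Delta^{-1}b(\rho)$ for nonlinear $b$. The discrete equation for $b(\rho)$ contains a numerical dissipation term that is bounded only in $L^1$, and this term cannot be paired with $\Delta^{-1}\operatorname{div}m$.

Section 7 avoids this obstruction by a different proof of the effective viscous flux identity. It uses a space-time frequency cutoff and Lipschitz truncation, in the spirit of the div–curl lemma of [CDM], and it tolerates any $L^1$-bounded defect.

Concentrations are excluded with convex test functions, following Serre [S]. The idea of capping their Hessians is from [HPZ]. The exponent $9/8$, and the strategy of proving a fractional momentum bound through a projected determinant estimate, are due to [LZ]. We prove versions of these estimates that survive the discretization errors. No result of the two preprints is assumed.

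## 2. Stability

We omit the index $h$ until Section 7. Constants in $\lesssim$ do not depend on $h$, which is taken small. Set

$$\kappa=h^{1+\varepsilon},\qquad w=\sqrt\rho,\qquad z=w\hat u,\qquad Y=w+|z|.$$

By (1.6), $\kappa\to0$ and $h^2/\kappa\to0$.

For $g\in X_h$, define

$$|g|_h^2=\|\nabla_hg\|_2^2+h^{-1}\sum_{\rm faces}\|[\![g]\!]\|_{L^2(\sigma)}^2,\qquad \|g\|_{1,h}=\|g\|_2+|g|_h,$$

and let $g^\flat$ be its mollification at scale $h$. We use the following standard finite element estimates (see [FKP, DE]):

$$\|\nabla g^\flat\|_2+h^{-1}\|g-g^\flat\|_2\lesssim|g|_h,\qquad\|g\|_q+h^{1/2}\|g\|_\infty\lesssim\|g\|_{1,h},\tag{2.1}$$

$$|u|_h+|\hat u|_h+h^{-1}\|\nabla u-\nabla_hu\|_{H^{-1}}\lesssim\|\nabla_hu\|_2\qquad(u\in V_h).\tag{2.2}$$

Here $q\le6$ if $d=3$, and $q<\infty$ if $d=2$.

Let $B_0$ be $B$ without its two middle terms. The trace inequality gives

$$|B(a,b)-B_0(a,b)|\lesssim h^{\beta/2}B_0(a,a)^{1/2}B_0(b,b)^{1/2}.\tag{2.3}$$

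**Renormalization.** Write $E_b(x|y)=b(x)-b(y)-b'(y)(x-y)$. Multiplying (1.3) by $b'(\rho)$ gives

$$D_tb(\rho)+\mathcal Ab(\rho)+(\rho b'(\rho)-b(\rho))\operatorname{div}_hu=-\mathcal D_b,\tag{2.4}$$

$$\mathcal D_b=\tau^{-1}E_b(\rho^-|\rho)+\sum_\sigma\frac{|\sigma|}{|K|}(\alpha_\sigma+h^\varepsilon)E_b(\rho^\sigma|\rho).$$

**Energy.** We have $F_h'\,(c-c^-)\ge F(c)-F(c^-)$. Where $\vartheta=1$, this follows from $F''\ge-1$. Where $|c|>1$, the tangent to $F$ at $c$ lies below $F$.

Test (1.4) with $u$, (1.3) with $-\frac12|\hat u|^2$, and (1.5) with $D_tc$. Adding (2.4) for $b=P$ gives

$$D_t\mathcal E_h+\int S:\nabla_hu+\mu^2+\mathcal D_P+\frac{\rho^-|\hat u-\hat u^-|^2}{2\tau}+\sum_\sigma\frac{|\sigma|}{2|K|}(\alpha_\sigma+h^\varepsilon)\rho^\sigma|\hat u-\hat u^\sigma|^2\le0.\tag{2.5}$$

Mass is conserved and $\rho$ is bounded in $L^\gamma$. Hence $\rho$ is bounded below on a set whose measure is bounded below, and Poincaré's inequality controls $u$. We obtain

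$$\sup_t\big(\|\rho\|_\gamma+\|Y\|_2+\|c\|_{1,h}\big)+\int_0^T\big(\|u\|_{1,h}^2+\|\mu\|_2^2\big)\lesssim1.\tag{2.6}$$

**Numerical dissipation.** Integrating (2.4) for the convex function $b=-\sqrt\rho$ bounds its $\mathcal D_b$ in $L^1(Q)$. Combining this with (2.5) and Taylor's formula, for every $b\in C^2(0,\infty)$,

$$\|\mathcal D_b\|_{L^1(Q)}\lesssim\sup_{x>0}\frac{|b''(x)|}{x^{\gamma-2}+x^{-3/2}}.\tag{2.7}$$

For $*$ equal to $-$ or to a face $\sigma$, define the jump size

$$j_*=|w^*-w|+w^*|\hat u^*-\hat u|.$$

For $b=\rho\log\rho$ we have $E_b(x|y)\ge(\sqrt x-\sqrt y)^2$. Thus (2.5) and (2.7) give

$$\iint_Q j_-^2+\sum_\sigma(\alpha_\sigma+h^\varepsilon)j_\sigma^2\lesssim h.\tag{2.8}$$

Also $E_P(x|y)\gtrsim(x^{\gamma/2}-y^{\gamma/2})^2$, so $\kappa\int_0^T|\rho^{\gamma/2}|_h^2\lesssim1$. For $d=3$, (2.1) then gives

$$\|\rho\|_{L^\gamma L^{3\gamma}}\lesssim\kappa^{-1/\gamma},\qquad\|\rho\|_{L^\gamma L^\infty}\lesssim(h\kappa)^{-1/\gamma}.\tag{2.9}$$

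In either dimension, $\|\rho\|_{L^\infty(Q)}\lesssim h^{-d/\gamma}$. Under (1.6), it follows that

$$\delta:=h^{1/4}+h\|\rho\|_{L^1L^\infty}^{1/2}\to0.\tag{2.10}$$

**Solvability for $\vartheta\equiv1$.** Given $u$, equation (1.3) is a linear system with a nonsingular M-matrix, so it has a unique positive solution. Given $\mu$, the second equation in (1.5) determines $c$ as the minimizer of a strictly convex coercive functional. Both dependences are continuous.

Pair the residuals of the remaining two equations with $(u,\mu)$. By the computation of (2.5), the result is at least $D_t\mathcal E_h+\int S:\nabla_hu+\mu^2$. This is positive on large spheres, so Brouwer's theorem gives a solution.

## 3. Consistency

A tilde denotes piecewise linear interpolation in time.

**Lemma 3.** *In distributions,*

$$\partial_t\tilde\rho+\operatorname{div}J=0,\qquad J=m+w\omega_0+N_0,\tag{3.1}$$

$$\partial_t\tilde m+\operatorname{div}\big(z\otimes z+pI-S+z\otimes\omega_1+w\omega_2+N_1\big)=f.\tag{3.2}$$

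*Here $f$ is a uniformly bounded measure. With $|\omega|=\sum_i|\omega_i|$ and $N=|N_0|+|N_1|+|\tilde\rho-\rho|+|\tilde m-m|$,*

$$\|\omega\|_{L^2(Q)}^2\lesssim\kappa,\qquad\|N\|_{L^1(Q)}\lesssim\delta,$$

$$|N_0|\lesssim h\rho|\nabla_hu|+\sum_\sigma\big(\alpha_\sigma(w+w^\sigma)j_\sigma+h^\varepsilon j_\sigma^2\big).\tag{3.3}$$

*Proof.* On each cell, let $\phi_\sigma$ be the lowest-order Raviart–Thomas field with normal component $1$ on $\sigma$ and $0$ on the other faces. Then $|\phi_\sigma|+h|\operatorname{div}\phi_\sigma|\lesssim1$. The fluxes in (1.2) are conservative, so $\mathcal Ag=\operatorname{div}J[g]$ in distributions, where

$$J[g]=g\hat u+\sum_\sigma R_\sigma(g)\phi_\sigma,\qquad R_\sigma(g)=g\,(u_\sigma-\hat u)\cdot n_\sigma+(\alpha_\sigma+h^\varepsilon)(g-g^\sigma).\tag{3.4}$$

Take $J=J[\rho]$.

Let $\Pi\varphi\in V_h$ have the same face means as $\varphi$. Put $y=(x-x_K)/d$, where $x_K$ is the barycentre of $K$. The divergence theorem gives

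$$\int_K\nabla\Pi\varphi=\int_K\nabla\varphi,\qquad\int_K\Pi\varphi=\int_K(\varphi+y\cdot\nabla\varphi).$$

Hence (1.4), tested with $\Pi\varphi$, is a balance law for $\tilde m$ with flux

$$z\otimes z+pI-S+\sum_\sigma R_\sigma(m)\otimes(\phi_\sigma-y\operatorname{div}\phi_\sigma)-D_tm\otimes y.$$

Its source is $f:\varphi\mapsto-\int\mu\nabla_hc\cdot\Pi\varphi$, which is a bounded measure by (2.6).

From $m^*-m=\hat u(\rho^*-\rho)+\rho^*(\hat u^*-\hat u)$ we get

$$|\rho^*-\rho|+|m^*-m|\lesssim(Y+Y^*+j_*)\,j_*.\tag{3.5}$$

We now estimate the errors in $L^1(Q)$.

- The time differences are $O(h^{1/2})$ by (3.5) and (2.8).
- The terms containing $u_\sigma-\hat u$ are bounded by $h\|\rho+|m|\|_{L^2(Q)}\|\nabla_hu\|_{L^2(Q)}\lesssim\delta$.
- We have $\iint\alpha_\sigma(Y+Y^\sigma)^2\lesssim\|u\|_{L^1L^\infty}\lesssim h^{-1/2}$. So the terms containing $\alpha_\sigma$ are $O(h^{1/4})$ by (3.5) and (2.8).

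For the terms containing $h^\varepsilon$, put $a=w^\sigma-w$ and $b=w^\sigma(\hat u^\sigma-\hat u)$. Then

$$\rho^\sigma-\rho=2wa+a^2,\qquad m^\sigma-m=2za+wb+ab+\hat u a^2.$$

The terms linear in $(a,b)$ define the $\omega_i$. They satisfy $|\omega|\lesssim h^\varepsilon\sum_\sigma j_\sigma$, so $\|\omega\|_2^2\lesssim\kappa$. The terms $a^2$ and $ab$ contribute $O(h)$.

Finally, $|\hat ua|$ is bounded both by $\|u\|_\infty j_\sigma$ and by $Y+Y^\sigma+j_\sigma$. Therefore

$$h^\varepsilon\iint|\hat u|a^2\lesssim h+h^\varepsilon\|j_\sigma\|_{L^2(Q)}^{3/2}\|u\|_{L^2L^\infty}^{1/2}\lesssim h+h^{1/2+\varepsilon/4}\lesssim h^{1/4}.\qquad\square$$

## 4. Convex test functions

**Lemma 4.** *Let the variable in $\mathbb R^n$ be $x$ (so $n=d$) or $(t,x)$ (so $n=d+1$). Let $g\ge0$ be bounded with compact support, and let $\Lambda>0$. There is a convex $\Phi$ on $\mathbb R^n$ with*

$$\operatorname{Lip}\Phi\le C_n\Big(\int g\Big)^{1/n},\qquad\nabla_x^2\Phi\le\Lambda I,$$

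*whose pointwise Hessian satisfies, almost everywhere,*

$$\det\nabla^2\Phi\ge g\quad\text{or}\quad\Delta_x\Phi\ge\Lambda.$$

*Proof.* By Brenier's theorem, there is a convex $\Psi$ whose gradient maps the density $g$ to Lebesgue measure on the centred ball of volume $\int g$. We may take $\operatorname{Lip}\Psi$ to be at most the radius of this ball. By McCann's theorem, $\det\nabla^2\Psi=g$ a.e. on $\{g>0\}$. See [V, Theorems 2.12 and 4.8].

Define, omitting $t$ if $n=d$,

$$\Phi(t,x)=\sup\Big\{\sum_i\lambda_i\big(\Psi(t,x+y_i)-\tfrac\Lambda2|y_i|^2\big):\ \lambda_i\ge0,\ \sum\lambda_i=1,\ \sum\lambda_iy_i=0\Big\}.$$

This function is finite and convex, $\Phi\ge\Psi$, and $\operatorname{Lip}\Phi\le\operatorname{Lip}\Psi$. Moreover, $\Phi-\frac\Lambda2|x|^2$ is the concave envelope in $x$ of $\Psi-\frac\Lambda2|x|^2$. Hence $\nabla_x^2\Phi\le\Lambda I$. The supremum is attained, because $\Psi-\frac\Lambda2|x|^2$ tends to $-\infty$ superlinearly.

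Consider a point where $\Phi$ and $\Psi$ are both twice differentiable. If $\Phi=\Psi$ there, then $\nabla^2\Phi\ge\nabla^2\Psi$. Otherwise the envelope is affine on an open segment through $x$, and the second derivative of $\Phi$ along that segment equals $\Lambda$. $\square$

To use $\Phi$ as a test function, we mollify it and multiply its derivatives by a fixed cutoff $0\le\chi\in C_c^\infty(\mathbb R^d)$ equal to $1$ on a period cell. Mollification preserves convexity and both upper bounds. Convexity gives $\int|\nabla^2\Phi|\lesssim\operatorname{Lip}\Phi$ on bounded sets. We then remove the mollification by Fatou's lemma.

We also use $A:H\ge n(\det A\det H)^{1/n}$ for symmetric matrices $A,H\ge0$.

## 5. The kinetic energy does not concentrate

**Proposition 5.** *Let $d=3$ and $9/8<\gamma\le3/2$, and assume (1.6). Then $m$ is bounded in $L^2H^{-1+s/4}$ for some $s>0$.*

*Proof.* For $0<r\le1$, let $g_r$ denote spatial convolution with the probability density proportional to $e^{-|x|/r}$. Its symbol is $(1+r^2|\xi|^2)^{-2}$, and

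$$|\nabla g_r|\le r^{-1}|g|_r,\qquad |g|_r(x+y)\le e^{|y|/r}|g|_r(x),\qquad\|g_r\|_\infty\lesssim r^{-3/q}\|g\|_q.\tag{5.1}$$

By summation over dyadic $r$, it suffices to prove

$$r^2\|m_r\|_{L^2(Q)}^2\lesssim r^s.\tag{5.2}$$

The Cauchy–Schwarz inequality gives

$$|m_r|^2\le\rho_r\,(|z|^2)_r\lesssim r^{-3}\rho_r.\tag{5.3}$$

In particular, we may assume that $r$ is smaller than a fixed constant.

**Step 1: small scales and parameters.** By (5.3), (5.1) and (2.9), $\|m_r\|_{L^2(Q)}^2\lesssim(r\kappa)^{-1/\gamma}$. This proves (5.2) for $r\le r_*:=\kappa^{1/(2\gamma-1-s\gamma)}$.

For $r\ge r_*$, set $\Lambda=r^{2\gamma-3-4s}$. We claim that $s>0$ can be fixed so that

$$4s\le2\gamma-\tfrac94,\qquad r_*\ge h,\qquad\Lambda(\delta+\kappa)\lesssim1.\tag{5.4}$$

Put $a=1+\varepsilon$ and $\theta=\frac{3-2\gamma}{2\gamma-1}<1$. By (2.9), (2.10) and continuity in $s$, it is enough to have

$$a<2\gamma-1,\qquad a\theta<\tfrac14,\qquad a\theta<1-\tfrac{1+a}{2\gamma}.$$

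Condition (1.6) says that $a<a_*:=\frac{2\gamma-2}{2-\gamma}$. At $a=a_*$, the non-strict forms of the first and third inequalities follow from $\gamma\le3/2$. The non-strict form of the second follows from

$$8(\gamma-1)(3-2\gamma)\le1\le(2-\gamma)(2\gamma-1).$$

All three are strict for $a<a_*$, which proves (5.4). Note also that $\Lambda\le r^{-3/4}$.

**Step 2: a moving frame.** For $|v|\le1$, define

$$\langle g\rangle(x)=\int_0^Tg_r(t,x+tv)\,dt.$$

Let $S_\xi(t)$ be the spatial Fourier coefficients of $S$. Plancherel's theorem in the variable $v\cdot\xi$ gives the velocity averaging estimate (compare [GLPS])

$$\int_{|v|\le1}\Big|\int_0^TS_\xi(t)e^{itv\cdot\xi}dt\Big|^2dv\lesssim\frac1{1+|\xi|}\int_0^T|S_\xi|^2dt.$$

We can therefore fix $v$, depending on $h$ and $r$, such that

$$\|\langle S\rangle\|_{H^{1/2+s}}\lesssim r^{-s}.\tag{5.5}$$

Put $q=\tilde m-\tilde\rho v$ and $z_v=z-wv$. Lemma 3 gives

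$$
\begin{aligned}
&(\partial_t+v\cdot\nabla)\tilde\rho+\operatorname{div}\big(wz_v+O(w|\omega|+N)\big)=0,\\
&(\partial_t+v\cdot\nabla)q+\operatorname{div}(G-S)=f,
\end{aligned}\tag{5.6}
$$

where, after adding the constant matrix $I$,

$$G=z_v\otimes z_v+(p+1)I+z_v\otimes\omega_1+O(w|\omega|+N).$$

Define

$$e=|\omega|^2+N+r|f|+\Lambda^{-1}|S|^2,\qquad \mathbb B=\big\langle z_v\otimes z_v+(p+1+e)I\big\rangle,\qquad\Theta=\operatorname{tr}\mathbb B.$$

By (5.4), the total mass of $e$ is $O(\Lambda^{-1})$.

For symmetric $H\ge0$, we have $|z_v\cdot H\omega_1|\le\frac12z_v\cdot Hz_v+\frac12|\omega|^2\operatorname{tr}H$. We also have $w^2\le p+1$. Hence

$$\langle G\rangle:H\ge\tfrac12\mathbb B:H-C\langle e\rangle\operatorname{tr}H.\tag{5.7}$$

**Step 3: a determinant estimate.** Apply Lemma 4 with $n=3$ and

$$g=\langle p\rangle\min(\Lambda,\sqrt\Theta)$$

on a period cell. Write $X=\int g$.

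Since $\mathbb B\ge\langle p\rangle I$, we have $\det\mathbb B\ge\frac13\Theta\langle p\rangle^2\ge\frac13g^2$. Either alternative in Lemma 4 therefore gives $\mathbb B:\nabla^2\Phi\ge g$.

Integrating the second equation of (5.6) along the lines $x+tv$ shows that $\operatorname{div}\langle G-S\rangle$ is bounded in $L^1$. The tensor $\langle G\rangle$ is also bounded in $L^1$. Test with $\varphi=\chi\nabla\Phi$.

We have $\|\varphi\|_\infty+\|\nabla\varphi\|_1\lesssim X^{1/3}$. Thus $\|\varphi(\cdot+y)-\varphi\|_2^2\lesssim X^{2/3}|y|$, and so $\|\varphi\|_{H^{1/2-s}}\lesssim X^{1/3}$. By (5.5) and (5.7),

$$X\lesssim X^{1/3}r^{-s}+\Lambda\|\langle e\rangle\|_1\lesssim X^{1/3}r^{-s}+1.$$

Consequently

$$X\lesssim r^{-3s/2}.\tag{5.8}$$

**Step 4: a lower bound for $\Theta$.** Let $U(t)=(\tilde\rho_r,q_r)(t,x+tv)$. By (5.6), (5.1) and $|S|\le\Lambda+\Lambda^{-1}|S|^2$,

$$\int_0^T\big(|U|+r|U'|\big)\,dt\lesssim\Theta(x)+\Lambda.$$

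This bounds $r\sup_t|U|$. At the end of each time step, $(\tilde\rho,\tilde m)=(\rho,m)$. By (5.1), $\Theta$ changes by at most a constant factor over distances $\tau\lesssim r$. Hence, for all $t$,

$$r(\rho_r+|m_r|)(t,x+tv)\lesssim\Theta(x)+\Lambda.$$

On the set $\mathcal H=\{\rho_r\ge r^{s-2}\}$ we have $r\rho_r\ge r^{s-1}$. Since $s<1/4$ and $\Lambda\le r^{-3/4}$, the term $\Lambda$ can be absorbed there when $r$ is small. Thus (5.8) implies

$$\iint_{\mathcal H}p_r\min\big(\Lambda,(r|m_r|)^{1/2}\big)\lesssim r^{-3s/2}.\tag{5.9}$$

**Step 5: conclusion.** Jensen's inequality gives $p_r\ge\rho_r^\gamma$. On $\mathcal H$, (5.3) yields both

$$\frac{r^2|m_r|^2}{p_r}\lesssim r^{-1}\rho_r^{1-\gamma}\le r^{3s}\Lambda$$

and

$$\frac{r^2|m_r|^2}{p_r}\lesssim(r|m_r|)^{1/2}r^{-3/4}\rho_r^{3/4-\gamma}\le r^{2\gamma-9/4-s}(r|m_r|)^{1/2}\le r^{3s}(r|m_r|)^{1/2}.$$

By (5.9), $r^2\iint_{\mathcal H}|m_r|^2\lesssim r^{3s/2}$. Outside $\mathcal H$, we have $r^2|m_r|^2\le r^s(|z|^2)_r$. This proves (5.2). $\square$

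**Corollary 6.** *Under (1.6), if $d=2$ or $\gamma>9/8$, then*

$$\lim_{M\to\infty}\limsup_{h\to0}\iint_{|\hat u|>M}|z|^2=0.\tag{5.10}$$

*Proof.* By (2.6), the times at which $\|u\|_{1,h}>A$ contribute $O(A^{-2})$. So it suffices to consider the times with $\|u\|_{1,h}\le A$, for fixed $A$.

If $\gamma>d/2$, Hölder's inequality and (2.1) bound $\int\rho|\hat u|^{2+s}$ at these times for some $s>0$. This gives (5.10).

Otherwise put $g=(1-M/|\hat u|)_+\hat u$. Then $\|g\|_{1,h}\lesssim A$ and $\|g\|_2\lesssim A^3M^{-2}$. Splitting $g=g^\flat+(g-g^\flat)$ gives

$$\int_{|\hat u|>2M}|z|^2\le2\int m\cdot g\le C_A\big(M^{-s/2}\|m\|_{H^{-1+s/4}}+h\|m\|_2\big).$$

Integrate in time, and use Proposition 5 and $h\|m\|_{L^2(Q)}\lesssim\delta$. $\square$

By (2.6), condition (5.10) is equivalent to equi-integrability of $|z|^2$ along the sequence. **From now on we assume only $\gamma>1$, (1.6) and (5.10).**

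## 6. The pressure does not concentrate

**Proposition 7.** *Uniformly in $R\ge1$, as $h\to0$,*

$$\iint_{\rho>R}p\lesssim R^{-1/(2d+2)}+o(1).\tag{6.1}$$

*Consequently $p=p'+p''$, where $p'$ is bounded in $L^{q_0}(Q)$ for some $q_0\in(1,2)$ and $p''\to0$ in $L^1(Q)$.*

*Proof.* Let $W=\sqrt{\tilde\rho}$, and define

$$\mathbb A=(W,z)\otimes(W,z)+\operatorname{diag}(0,pI),\qquad E=J+\tilde m-2Wz.$$

Then $\mathbb A\ge0$ and $\det\mathbb A=\tilde\rho\,p^d$.

**Step 1: the structure of $E$.** We claim that

$$|E|\le We_1+e_2,\qquad\|e_1\|_{L^2(Q)}\to0,\qquad\|e_2\|_{L^1_xL^2_t}\to0.\tag{6.2}$$

The following terms are admissible, provided their factors are constant on time steps.

1. A term that is $o(h^{1/2})$ in $L^1(Q)$, because $\|\cdot\|_{L^2_t}\le\tau^{-1/2}\|\cdot\|_{L^1_t}$.
2. A product $Zj$ with $Z^2$ equi-integrable and $\|j\|_{L^2(Q)}\lesssim h^{1/2}$. Its part on $\{Z\le h^{-1/4}\}$ tends to zero in $L^2(Q)$, and the rest is of type 1.
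3. A product $wg$ with $g\to0$ in $L^2(Q)$. Indeed $w\le W+j_-$, and $j_-g$ is of type 1.

Now $|E|\le w|\omega|+|N_0|+|m-m^-|+2|z|j_-$. The first term is of type 3. The last two are of types 1 and 2, by (3.5) and (5.10).

For $N_0$ we use (3.3). The term $h^\varepsilon j_\sigma^2$ is of type 1. The term $\alpha_\sigma(w+w^\sigma)j_\sigma$ is of type 2, with $j=\sqrt{\alpha_\sigma}\,j_\sigma$. Indeed, $\alpha_\sigma(\rho+\rho^\sigma)$ is controlled by the values of the equi-integrable function $|m|+h\rho|\nabla_hu|$ in the two cells.

It remains to treat $h\rho|\nabla_hu|$. If $\gamma>d/2$, it is of type 3, since $h\|w\|_\infty\to0$. Otherwise (2.9) and (1.6) give

$$\iint\rho^2\lesssim\int_0^T\|\rho\|_\infty^{2-\gamma}dt\lesssim(h\kappa)^{-(2-\gamma)/\gamma}=o(h^{-1}),$$

so it is of type 1. This proves (6.2).

**Step 2: testing.** Apply Lemma 4 with $n=d+1$, $\Lambda=R^{1/(d+1)}$ and

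$$g=R\rho^{\gamma-1}\mathbf 1_D,\qquad D=\{\rho>R,\ \tilde\rho\ge\rho/2\},$$

on $(0,T)$ times a period cell. Since $\int g\le\iint p$, we have $\operatorname{Lip}\Phi\lesssim1$. Either alternative in Lemma 4 gives $\mathbb A:\nabla^2\Phi\ge\Lambda p$ on $D$.

Test (3.1) with $\chi\Phi_t$ and (3.2) with $\chi\nabla_x\Phi$, and add. The time boundary terms, the force term and the terms containing $\nabla\chi$ are bounded. The viscous term is $O(\Lambda^{1/2})$, because $\iint\chi|\nabla_x^2\Phi|^2\lesssim\Lambda$. Hence

$$\iint\chi\big(\mathbb A:\nabla^2\Phi+E\cdot\nabla_x\Phi_t\big)\lesssim\Lambda^{1/2}+o(1)\Lambda.\tag{6.3}$$

Positivity of the Hessian implies

$$|\nabla_x\Phi_t|\le(\Lambda\Phi_{tt})^{1/2},\qquad W\Phi_{tt}^{1/2}\le(\mathbb A:\nabla^2\Phi)^{1/2}+\Lambda^{1/2}|z|.$$

Therefore

$$We_1|\nabla_x\Phi_t|\le\tfrac12\mathbb A:\nabla^2\Phi+\Lambda(e_1^2+e_1|z|).$$

Since $\int_0^T\Phi_{tt}\,dt\lesssim1$ for every $x$, we also have

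$$\iint\chi e_2|\nabla_x\Phi_t|\lesssim\Lambda^{1/2}\|e_2\|_{L^1_xL^2_t}.$$

Thus (6.3) gives $\iint_Dp\lesssim\Lambda^{-1/2}+o(1)$. The condition $\tilde\rho\ge\rho/2$ holds on the second half of each time step, so (6.1) follows.

For the last assertion, choose $R_h\to\infty$ so that the $o(1)$ term is at most $R_h^{-1/(2d+2)}$. Set $p'=p\mathbf 1_{\rho\le R_h}$, and take $q_0$ with $\gamma(q_0-1)<1/(2d+2)$. $\square$

## 7. Proof of Theorem 1

We restore the index $h$ and pass to subsequences freely. A bar denotes a weak limit, and $\rho,u,m,c,\mu$ denote the weak limits of the unknowns. By (2.2), $u\in L^2H^1$, $\hat u_h\rightharpoonup u$ and $\nabla_hu_h\rightharpoonup\nabla u$.

Let $T_k(x)=kT_1(x/k)$, where $T_1$ is smooth and concave, equals $x$ on $[0,1]$, and equals $2$ on $[3,\infty)$. By (2.4), (2.7), (2.8) and (3.4),

$$\partial_t\widetilde{T_k(\rho_h)}+\operatorname{div}J[T_k(\rho_h)]=\big(T_k(\rho_h)-\rho_hT_k'(\rho_h)\big)\operatorname{div}_hu_h-\mathcal D_{T_k},\tag{7.1}$$

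with $\|\mathcal D_{T_k}\|_{L^1(Q)}\le Ck^{1-\gamma}$. For fixed $k$, the same estimates show that:

- the flux $J[T_k(\rho_h)]$ is bounded in $L^2(Q)$ and differs from $T_k(\rho_h)\hat u_h$ by $o(1)$ in $L^1(Q)$;
- $\widetilde{T_k(\rho_h)}-T_k(\rho_h)\to0$ in $L^q(Q)$ for every $q<\infty$;
- $\int_0^T|T_k(\rho_h)|_h^2\lesssim\kappa^{-1}$.

### 7.1 The inertial terms

Let $g_h$ be $\rho_h$, $m_h$ or $T_k(\rho_h)$. It is bounded in $L^\infty L^q$ for some $q>1$, and its spatial Fourier coefficients are bounded in $BV(0,T)$.

Suppose that $v_h$ is bounded in $L^\infty(Q)$ and $\int_0^T|v_h|_h^2\lesssim1$. Then

$$g_hv_h\rightharpoonup\bar g\,\bar v.\tag{7.2}$$

Indeed, by (2.1), mollifying $v_h$ in space at scale $\ell$ changes it by $O(\ell+h)$ in $L^2(Q)$, hence by a small amount in $L^{q'}(Q)$. Moving the mollifier to the other factor makes that factor strongly convergent.

Let $v_h^M$ be the radial truncation of $\hat u_h$ at height $M$. Then

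$$\iint(1+\rho_h)|\hat u_h-v_h^M|\lesssim M^{-1}.$$

So (7.2) gives $m=\rho u$ and $T_k(\rho_h)\hat u_h\rightharpoonup\overline{T_k}\,u$.

Let $\mathcal K=\lim\iint|z_h|^2$. By (5.10), (7.2) and Jensen's inequality,

$$\mathcal K=\lim_{M\to\infty}\iint\rho u\cdot\overline{v^M},\qquad\iint\rho\,|\overline{v^M}|^2\le\iint\rho\,\overline{|v^M|^2}\le\mathcal K.$$

Fatou's lemma and the Cauchy–Schwarz inequality now give $\mathcal K=\iint\rho|u|^2$. Hence, for every smooth $V$,

$$\iint\rho_h|\hat u_h-V|^2\to\iint\rho|u-V|^2.\tag{7.3}$$

The right side can be made arbitrarily small by the choice of $V$.

**Lemma 8.** *If $\varphi_h$ is uniformly Lipschitz in $(t,x)$ and $\varphi_h\to0$ uniformly, then*

$$\iint(p_hI-S_h):\nabla\varphi_h\to0.$$

*Proof.* Test (3.2) with $\varphi_h$ and subtract (3.1) tested with $V\cdot\varphi_h$. The consistency errors tend to zero, as do all terms containing an undifferentiated $\varphi_h$. This leaves

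$$\iint(p_hI-S_h):\nabla\varphi_h=-\iint\rho_h(\hat u_h-V)\cdot(\partial_t\varphi_h+\hat u_h\cdot\nabla\varphi_h)+o(1).$$

Apply the Cauchy–Schwarz inequality and (7.3). $\square$

### 7.2 The effective viscous flux

**Proposition 9.** *For every $k$ and every $t_0\le T$,*

$$\int_0^{t_0}\!\!\int_\Omega\big(\overline{pT_k}-\bar p\,\overline{T_k}\big)=(\nu+\eta)\int_0^{t_0}\!\!\int_\Omega\big(\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u\big).\tag{7.4}$$

*Proof.* Regard $Q$ as a $(d+1)$-dimensional torus, and put

$$g_h=\mathbf 1_{t<t_0}\big(\widetilde{T_k(\rho_h)}-\overline{T_k}\big).$$

This sequence is bounded in $L^\infty$ and tends weakly to zero. By (7.1) and its limit,

$$\partial_tg_h=\operatorname{div}G_h+\pi_h,\tag{7.5}$$

where $G_h$ is bounded in $L^2$ and $\pi_h$ is a bounded sequence of measures. The jumps at $t=0$ and $t=t_0$ are included in $\pi_h$.

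**Step 1: a frequency cutoff.** Choose an even $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $\lambda\ge1$, let $\mathcal M_\lambda$ be the multiplier with symbol $\psi(\xi_0/(\lambda|\xi|))$, taken to be zero when $\xi=0$. Here $\xi_0$ is the time frequency.

This symbol is homogeneous of degree zero and smooth away from the origin. By Mikhlin's theorem, dilation invariance and transference, $\mathcal M_\lambda$ is bounded on $L^q$ for $1<q<\infty$, uniformly in $\lambda$.

Apart from the mean of $g_h$, which tends to zero, (7.5) gives

$$(1-\mathcal M_\lambda)g_h=(1-\mathcal M_\lambda)\partial_t^{-1}\operatorname{div}G_h+(1-\mathcal M_\lambda)\partial_t^{-1}\pi_h.$$

The first term is $O(1/\lambda)$ in $L^2$.

The second term is precompact in $L^1$ for fixed $\lambda$. Indeed, its multiplier has order $-1$, and measures embed compactly in $W^{-1,q}$ for $1<q<1+1/d$. The sum tends weakly to zero, so every limit point of the second term is also $O(1/\lambda)$ in $L^2$.

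Thus $\limsup_h\|(1-\mathcal M_\lambda)g_h\|_1\lesssim1/\lambda$. By interpolation,

$$\lim_{\lambda\to\infty}\limsup_{h\to0}\|(1-\mathcal M_\lambda)g_h\|_q=0\qquad(q<\infty).\tag{7.6}$$

**Step 2: testing.** Set $\varphi_h=\nabla\Delta^{-1}\mathcal M_\lambda g_h$. Because of the cutoff, $\partial_t\varphi_h$ and $\nabla\varphi_h$ are both smooth zero-order multipliers applied to $g_h$. So, for fixed $\lambda$, the sequence $\varphi_h$ is bounded in $W^{1,q}(Q)$ for all $q<\infty$ and tends to zero uniformly.

Lipschitz truncation [AF] gives, for each $L>0$, functions $\varphi_h^L$ such that

$$\|\nabla_{t,x}\varphi_h^L\|_\infty\lesssim L,\qquad\|\varphi_h^L\|_\infty\lesssim\|\varphi_h\|_\infty,\qquad\|\nabla_{t,x}(\varphi_h^L-\varphi_h)\|_q\le C_{q,\lambda}L^{-1}.$$

Apply Lemma 8 to $\varphi_h^L$. By Proposition 7, we may replace $p_h$ by $p_h'$, which is bounded in $L^{q_0}$. Let $L\to\infty$, and then let $\lambda\to\infty$ using (7.6). We obtain

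$$\iint\big(p_h'-(\nu+\eta)\operatorname{div}_hu_h-\nu\Xi_h\big)g_h\to0,\tag{7.7}$$

where

$$\Xi_h=\Delta^{-1}\operatorname{div}\operatorname{div}(\nabla_hu_h)-\operatorname{div}_hu_h.$$

**Step 3: the nonconforming error.** The function $\Xi_h$ is bounded in $L^2(Q)$. It would vanish if $\nabla_hu_h$ were the distributional gradient of $u_h$. By (2.2), it is therefore $O(h)$ in $L^2H^{-1}$, and in particular $\Xi_h\rightharpoonup0$.

Splitting $T_k(\rho_h)$ as in (2.1) gives

$$\Big|\int_0^{t_0}\!\!\int\Xi_hT_k(\rho_h)\Big|\lesssim h\kappa^{-1/2}\to0.$$

Hence $\iint\Xi_hg_h\to0$, and (7.7) gives (7.4). $\square$

### 7.3 Strong convergence of the density

We follow [FNP], keeping track of the numerical defect. Constants in this subsection do not depend on $k$.

By convexity, $\bar p\ge\rho^\gamma$ and $\overline{T_k}\le T_k(\rho)$. Moreover,

$$(x^\gamma-y^\gamma)(T_k(x)-T_k(y))\ge|T_k(x)-T_k(y)|^{\gamma+1}.$$

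It follows that

$$\overline{pT_k}-\bar p\,\overline{T_k}\ge\overline{|T_k(\rho_h)-T_k(\rho)|^{\gamma+1}}\ge0.\tag{7.8}$$

The right side of (7.4) is at most $C\limsup_h\|T_k(\rho_h)-T_k(\rho)\|_2$. Since $\gamma+1>2$, we conclude that

$$\limsup_h\|T_k(\rho_h)-T_k(\rho)\|_{\gamma+1}+\|\overline{T_k}-T_k(\rho)\|_{\gamma+1}\le C.\tag{7.9}$$

**The limit is renormalized.** Passing to the limit in (7.1) gives

$$\partial_t\overline{T_k}+\operatorname{div}(\overline{T_k}u)=s_k+\pi_k,$$

with initial value $T_k(\rho_0)$. Here $s_k=\overline{(T_k-\rho T_k')\operatorname{div}u}$, and $\pi_k$ is a measure on $[0,T)\times\Omega$ of mass at most $Ck^{1-\gamma}$.

Let $b\in C^1[0,\infty)$ with $b'=0$ on $[M,\infty)$. Mollify in space, then use the DiPerna–Lions commutator lemma [DL] and the $BV$ chain rule in time. This gives the renormalized equation for $b(\overline{T_k})$. Its source is $b'(\overline{T_k})s_k$ plus a measure of mass at most $C\|b'\|_\infty k^{1-\gamma}$.

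For $k\ge2M$, (7.9) implies

$$\limsup_h\big|\{\rho_h\ge k,\ \overline{T_k}\le M\}\big|\le Ck^{-\gamma-1}.$$

Since $|T_k(x)-xT_k'(x)|\le2k\mathbf 1_{x\ge k}$, we get

$$\|b'(\overline{T_k})s_k\|_1\le C\|b'\|_\infty k^{(1-\gamma)/2}.$$

As $k\to\infty$, $\overline{T_k}\to\rho$ in $L^1$ and both sources vanish. Hence $(\rho,u)$ is a renormalized solution with initial value $\rho_0$.

**There are no oscillations.** Let $L_k(x)=x\int_1^xT_k(y)y^{-2}dy$. This function is convex, is affine for large $x$, and satisfies $xL_k'-L_k=T_k$. It is admissible in the renormalized equation, after subtracting a linear function and approximating near zero.

Compare that equation with the limit of (2.4), in which $\mathcal D_{L_k}\ge0$. By (7.4) and (7.8), for a.e. $t$,

$$\int\big(\overline{L_k}-L_k(\rho)\big)(t)\le\int_0^t\!\!\int\big(T_k(\rho)\operatorname{div}u-\overline{T_k\operatorname{div}u}\big)\le\int_0^t\!\!\int\big(T_k(\rho)-\overline{T_k}\big)\operatorname{div}u.$$

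The difference $T_k(\rho)-\overline{T_k}$ tends to zero in $L^1$, and hence in $L^2$ by (7.9). Letting $k\to\infty$ gives $\overline{\rho\log\rho}=\rho\log\rho$.

By strict convexity, $\rho_h\to\rho$ in measure. Proposition 7 upgrades this to convergence in $L^\gamma(Q)$. Then (7.3) gives $z_h\to\sqrt\rho\,u$ in $L^2(Q)$.

### 7.4 The phase field and the conclusion

This step follows [FPS]. By (2.6) and (1.5), $\|c_h\|_{1,h}$ is bounded and $D_tc_h$ is bounded in $L^1(Q)$. Hence $c_h\to c$ and $F_h'\to F'(c)$ in $L^2(Q)$.

The penalty term forces the jump part of $\nabla c_h$ to zero, so $\nabla_hc_h\rightharpoonup\nabla c$. Testing (1.5) with continuous interpolants of smooth functions and using (2.3) gives $\mu=\Delta c-F'(c)$. In particular $c\in L^2H^2$.

Taking $\psi=c_h$ in (1.5),

$$\limsup\iint|\nabla_hc_h|^2\le\lim\int_0^TB(c_h,c_h)=-\iint(\mu+F'(c))\,c=\iint|\nabla c|^2.$$

Therefore $\nabla_hc_h\to\nabla c$ in $L^2(Q)$, and (1.7) is proved.

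The products $\mu_h\nabla_hc_h$ and $u_h\cdot\nabla_hc_h$ now converge weakly in $L^1(Q)$ to $\mu\nabla c$ and $u\cdot\nabla c$. We can pass to the limit in (3.1), (3.2) and (1.5), including their initial terms. The energy inequality follows from (2.5) by lower semicontinuity. This proves Theorem 1. $\blacksquare$

## 8. Proof of Theorem 2

Place $\Omega$ inside a period cell and extend all functions by zero. Sections 2 and 3 are unchanged, except that density jumps are counted on interior faces only.

The estimates (2.2) hold for the extended velocity, so $u\in L^2H_0^1$. The numerical fluxes vanish on $\partial\Omega$, so (3.1) and (7.1) hold on the whole torus. Equation (3.2) holds inside $\Omega$. It remains to localize the steps that use it. Fix $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$.

**Kinetic energy.** Multiply (3.1) and (3.2) by $\zeta^2$. We obtain equations of the same form on the torus, with $(w,z,p,S)$ replaced by $(\zeta w,\zeta z,\zeta^2p,\zeta^2S)$. Both equations acquire sources bounded in $L^1(Q)$.

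Include these sources in the term $r|f|$ of $e$. Since $\zeta^2p\ge(\zeta^2\rho)^\gamma$, the proof of Proposition 5 applies and bounds $\zeta^2m$ in $L^2H^{-1+s/4}$. Corollary 6 then holds with the weight $\zeta^2$.

**Pressure and inertia.** In Proposition 7, take $\chi\in C_c^\infty(\Omega)$ and restrict $g$ to $\{\chi=1\}$. This gives the proposition on compact subsets of $\Omega$. The proof of (7.3) works with the weight $\zeta^2$. Hence Lemma 8 holds for test functions supported in a fixed compact subset.

**Effective flux.** In Proposition 9, multiply $g_h$ by $\zeta_0\in C_c^\infty(\Omega)$. Test with $\zeta\varphi_h^L$, where $\zeta=1$ on $\operatorname{supp}\zeta_0$. The error $\Xi_h$ is now formed from $\zeta\nabla_hu_h$. It is the sum of a term with the same bounds as before and

$$u_h\cdot\nabla\zeta-\Delta^{-1}\operatorname{div}\operatorname{div}(u_h\otimes\nabla\zeta).$$

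By (2.1), this additional term is bounded in $L^2H^1$, up to an error that is $O(h)$ in $L^2(Q)$. By (7.5), $g_h\to0$ in $L^2H^{-1}$. So their pairing tends to zero.

Thus (7.4) holds with every weight $\zeta_0$ and every $t_0$, and its two integrands agree a.e. in $Q$.

Section 7.3 now applies unchanged and gives $\rho_h\to\rho$ in $L^1(Q)$. Local equi-integrability gives (1.7) on interior subsets. This suffices to pass to the limit in the momentum equation, whose test functions are compactly supported. The energy inequality follows by lower semicontinuity. $\blacksquare$
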